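\documentclass[10pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pr}{pr}

\title{On the reconstruction of graphs of small excess}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The deck of a graph is the multiset of its vertex-deleted subgraphs. Kelly and Ulam conjectured that every graph with $n\ge3$ vertices is determined by its deck. By results of Kelly (1957) and Manvel (1969), this is true for graphs with at most $n$ edges. We prove it for every graph with at most
$$
n+c\,\frac{n\log\log n}{(\log n)^2}
$$
edges, where $c>0$ is an absolute constant. In particular, the conjecture holds for all sufficiently large graphs of any given cyclomatic number. The result extends to graphs of arbitrary density that contain a small sparse part. For example, a graph is determined by its deck if it has a pendant tree, or a path of vertices of degree two, whose order is at least a suitable constant times $(\log n)^2/\log\log n$.
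\end{abstract}

\section{Introduction}

The \emph{cards} of a graph $G$ are the graphs $G-v$, taken up to isomorphism, and the \emph{deck} of $G$ is the multiset of its cards. The graph is \emph{reconstructible} if every graph with the same deck is isomorphic to it. The reconstruction conjecture of Kelly \cite{kelly} and Ulam \cite{ulam} asserts that all finite simple graphs with at least three vertices are reconstructible. The classical results are surveyed in \cite{BH}, and \cite{survey} is a recent account.

We study the sparse end of the problem. The \emph{excess} of a connected graph with $n$ vertices and $n+r$ edges is $r$, one less than its cyclomatic number. Kelly \cite{kelly} settled disconnected graphs and the case $r=-1$, and Manvel \cite{manvel} settled the case $r=0$. Later extensions restrict the way in which the cycles are arranged. They cover cacti \cite{cacti}, outerplanar graphs \cite{giles}, and graphs in which one vertex meets all cycles \cite{MW}. We know of no earlier result that covers all large graphs of each fixed excess. We show in Theorem \ref{th:main} that a graph is reconstructible as soon as
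$$
r\le \frac{n}{62\,h(n)},
$$
for an explicit function $h(n)\sim 3(\log n)^2/\log\log n$. Nothing is assumed about its degrees, connectivity or symmetries.

Let $G$ be connected, with excess $r\ge1$. Its \emph{core} $C$ is its largest subgraph of minimum degree at least two. The components of $G-E(C)$ are trees, one rooted at each vertex of $C$, and we call them \emph{limbs}. The core is a subdivision of a multigraph of minimum degree at least three, the \emph{kernel}. The paths of $C$ (possibly closed) that replace the edges of the kernel are the \emph{threads}. The kernel has $r$ more edges than vertices, so it has at most $2r$ vertices and at most $3r$ edges. Thus $G$ is encoded by a small multigraph carrying a rooted tree at each vertex and a sequence of rooted trees along each edge. This encoding is standard in the enumeration of sparse graphs \cite{wright,NRR}. We prove that if $G$ is not reconstructible, then:
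\begin{enumerate}
\setlength{\itemsep}{-1pt}
\item Every limb has at most $h(n)$ vertices.
\item The limbs at the internal vertices of a thread have fewer than $3h(n)$ edges altogether.
\item Every thread has fewer than $17h(n)$ internal vertices.
\end{enumerate}
Summing over the kernel gives the theorem. The third property is deduced from the first two, and most of the work goes into these.

Reconstruction by means of limbs goes back to Bondy \cite{bondy} and to Greenwell and Hemminger~\cite{GH}, and was developed in \cite{KP,VY}. The core can be read from any card obtained by deleting a leaf, and the limbs can be found by counting. The difficulty is to decide where they are attached when the core has many automorphisms. Indeed, Bryant \cite{bryant} found non-isomorphic graphs with arbitrarily many leaves whose leaf-deleted cards coincide; see also \cite{lauri}. We show that a large limb in such a pair forces a permutation group of very large order. This step is in the spirit of the counting arguments of M\"uller \cite{muller} and of Alon, Caro, Krasikov and Roditty \cite{ACKR}. The group then contains large alternating groups. Using a theorem of Babai \cite{babai}, we show that it contains the corresponding symmetric groups as well, and this reduces the problem to a smaller one of the same kind.

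Section \ref{sec:prelim} states the results we quote, in Lemmas \ref{le:classical} and \ref{le:groups}, and proves the fact about alternating groups. Section \ref{sec:systems} solves an abstract version of the problem of placing the limbs. Section~\ref{sec:main} contains the proof of the main theorem and its extension to graphs with a sparse part.

We add a remark on the role of the group. Suppose that $b$ vertices carry pendant paths of lengths $0,1,\dots,b-1$, and that the automorphisms of the core induce exactly the even permutations of these vertices. Then the two classes of arrangements of the paths have the same leaf-deleted cards. So we must use that the group is the full automorphism group of a graph. Liebeck \cite{liebeck} proved that a graph whose automorphism group is isomorphic to $\Alt(b)$ has order exponential in $b$. We need the same conclusion when $\Alt(b)$ is only the group induced on $b$ of the vertices, a question recorded in \cite{JOT}. This is Lemma \ref{le:alt}.

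\section{Preliminaries}\label{sec:prelim}

Apart from kernels, graphs are finite and simple. Logarithms are to base $2$. A \emph{coloured graph} is a graph with an arbitrary colouring of its vertices, and its automorphisms are required to preserve colours. If $S\subseteq\Omega$, we regard $\Sym(S)$ and $\Alt(S)$ as groups of permutations of $\Omega$ that fix the points outside $S$. We put
$$
k(M)=3\log M+24,\qquad \kappa(M)=\max\Bigl\{80,\frac{k(M)}{\log k(M)}\Bigr\},\qquad h(n)=\kappa(2n)\log n .
$$

The following facts are due to Kelly \cite{kelly} and Manvel \cite{manvel}; see also \cite{BH}.

\begin{lemma}\label{le:classical}
Let $G$ and $H$ be graphs with $n\ge3$ vertices and the same deck.
\begin{enumerate}
\setlength{\itemsep}{-1pt}
\item[(a)] If $F$ has fewer than $n$ vertices, then $G$ and $H$ have the same number of subgraphs isomorphic to $F$. In particular they have the same number of edges, so that $G-v\cong H-v'$ implies $\deg_G v=\deg_H v'$.
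\item[(b)] If $G$ is disconnected or has at most $n$ edges, then $G\cong H$.
\end{enumerate}
\end{lemma}

We also need four results on finite groups. Part (a) below is a case of the Jordan--Liebeck theorem \cite[Theorem 5.2A]{DM}. Part (b) is Babai's Unaffected Stabilizer Theorem \cite[Section 1.3]{babai}, which depends on the classification of finite simple groups. Part (c) is due to Praeger and Saxl \cite{PS}, and part (d) is Scott's lemma \cite{scott}.

\begin{lemma}\label{le:groups}
\begin{enumerate}
\setlength{\itemsep}{-1pt}
\item[(a)] Let $|B|=b\ge24$, and let $t$ be an integer with $1\le t\le b/8$. A subgroup of $\Alt(B)$ of index less than $\binom bt$ preserves a set $S$ with $|S|<t$ and contains $\Alt(B\setminus S)$.
\item[(b)] Let $\Gamma$ be a permutation group on at most $M$ points, and let $\pi\colon\Gamma\to\Alt(b)$ be a surjective homomorphism, where $b>\max\{8,2+\log M\}$. Let $U$ be the set of points $z$ whose stabilizer satisfies $\pi(\Gamma_z)=\Alt(b)$. Then $\pi$ maps the pointwise stabilizer of $U$ onto $\Alt(b)$.
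\item[(c)] A primitive group of degree $b$ that does not contain $\Alt(b)$ has order less than $4^b$.
\item[(d)] Let $L$ be a subgroup of a direct product of finitely many non-abelian finite simple groups, projecting onto each factor. Then the factors can be partitioned into classes so that $L$ is the direct product of its projections to the classes, and each of these projections maps isomorphically onto every factor of its class.
\end{enumerate}
\end{lemma}

In the next proof we construct an automorphism by gluing partial ones.

\begin{lemma}\label{le:alt}
Let $X$ be a coloured graph with at most $M$ vertices, and let $B$ be a set of at least $k(M)$ vertices that is invariant under $\Aut X$. If the group induced on $B$ contains $\Alt(B)$, then it is $\Sym(B)$.
\end{lemma}

\begin{proof}
Let $\Gamma=\Aut X$ and $b=|B|$, and suppose that $\Gamma$ induces exactly $\Alt(B)$. Put $t=\lfloor b/8\rfloor$, so that $\binom bt\ge 8^t>M$. For each vertex $z$, the group induced on $B$ by $\Gamma_z$ has index at most $M$ in $\Alt(B)$. Let $\supp z$, the \emph{support} of $z$, be the set $S$ given by Lemma \ref{le:groups}(a). It has fewer than $t$ elements and is the complement of the largest orbit of $\Gamma_z$ on $B$. Hence $\supp(\gamma z)=\gamma(\supp z)$ for $\gamma\in\Gamma$, and $\supp x=\{x\}$ for $x\in B$. For $S\subseteq B$, let $X[S]$ be the set of vertices whose support is contained in $S$.

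Let $|S|\le b/2$. The pointwise stabilizer of $S$ in $\Gamma$ maps onto $\Alt(B\setminus S)$, and so does its subgroup fixing any one vertex of $X[S]$. Lemma \ref{le:groups}(b) applies, and gives the following.
\begin{equation}\label{eq:move}
\text{If $|S|\le b/2$ and $p,q\in B\setminus S$, then some $\rho\in\Gamma$ fixes $X[S]$ pointwise and maps $q$ to $p$.}
\end{equation}

Fix an odd permutation $\sigma$ of $B$. A map $\theta$ is \emph{good on $S$} if it restricts to an isomorphism between the coloured subgraphs induced on $X[S]$ and $X[\sigma S]$, and $\supp\theta(z)=\sigma(\supp z)$ for all $z\in X[S]$. It is then good on every subset of $S$. We write $S+p$ and $S-p$ for the addition and removal of an element. For disjoint sets $A,S\subseteq B$, put
$$
\partial(A,S)=\bigcup_{a\in A}X[(A-a)\cup S].
$$
This is the set of vertices of $X[A\cup S]$ whose support does not contain $A$.

\medskip
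\emph{Claim. Let $A,S\subseteq B$ be disjoint, with $|A|\le 2t$. Let $\theta$ be a map with domain $\partial(A,S)$ that is good on $(A-a)\cup S$ for each $a\in A$. Suppose that, for every $T\subseteq S$ with $|T|\le 4t-2|A|$, the restriction of $\theta$ to $\partial(A,T)$ extends to a map good on $A\cup T$. Then $\theta$ extends to a map good on $A\cup S$.}
\medskip

We use downward induction on $|A|$ and, for fixed $|A|$, induction on $|S|$. If $|A|=2t$, then two supports cannot cover $A$. So any two vertices of $X[A\cup S]$ lie in a common set $X[(A-a)\cup S]$, and the same holds for $\sigma A$ and $\sigma S$. It follows that $\theta$ is already good on $A\cup S$.

Let $|A|<2t$. We may assume that $|S|>4t-2|A|$. Choose $p\in S$. By induction on $|S|$, the restriction of $\theta$ to $\partial(A,S-p)$ extends to a map $\theta'$ on $X[A\cup(S-p)]$ that is good on $A\cup(S-p)$. The maps $\theta$ and $\theta'$ agree where both are defined, and their union $\theta''$ has domain
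$$
\partial(A,S)\cup X[A\cup(S-p)]=\partial(A+p,S-p).
$$
It is enough to apply the claim to $A+p$, $S-p$ and $\theta''$. Only its last hypothesis needs checking, so let $T\subseteq S-p$ with $|T|\le 4t-2|A|-2$.

Choose $q\in (S-p)\setminus T$. By assumption there is a map $\eta$, good on $A\cup(T+p+q)$, that agrees with $\theta$ on $\partial(A,T+p+q)$. Then $\alpha=\eta^{-1}\theta'$ is an automorphism of the coloured graph induced on $X[A\cup(T+q)]$. It preserves the support of each vertex and fixes $\partial(A,T+q)$ pointwise. Since $|A\cup T|\le4t\le b/2$, by \eqref{eq:move} some $\rho\in\Gamma$ fixes $X[A\cup T]$ pointwise and maps $q$ to $p$. Now $\beta=\rho\alpha\rho^{-1}$ is a support-preserving automorphism of the coloured graph induced on $X[A\cup(T+p)]$. It fixes $\partial(A,T+p)$ pointwise and agrees with $\alpha$ on $X[A\cup T]$. Therefore $\eta\beta$ is good on $A\cup(T+p)$, agrees with $\theta$ on $\partial(A,T+p)$, and agrees with $\theta'$ on $X[A\cup T]$. The union of these two sets is $\partial(A+p,T)$, so $\eta\beta$ is the required extension. This proves the claim.

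Take $A=\emptyset$, $S=B$ and the empty map. If $|T|\le4t\le b-2$, some even permutation of $B$ agrees with $\sigma$ on $T$, and any element of $\Gamma$ inducing it is good on $T$. The claim yields a map that is good on $B$. It is an automorphism of $X$, so it preserves $B$, and by the condition on supports it induces $\sigma$ there. This is a contradiction.
\end{proof}

\section{Balanced systems}\label{sec:systems}

Let $X$ be a coloured graph, let $\Omega$ be a set of vertices invariant under $\Aut X$, and let $\Gamma$ be the group induced on $\Omega$. We call the elements of $\Omega$ \emph{points}. Let $I$ be a finite linearly ordered set of at least two \emph{labels}. The group $\Gamma$ acts on the set $I^\Omega$ of \emph{labellings}. We denote by $\varphi^{y\to j}$ the labelling obtained from $\varphi$ by changing the label of $y$ to $j$. For a function $w\colon I^\Omega\to\mathbb R$ and labels $i<j$, define
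$$
(E_{ij}w)(\varphi)=\sum_{y:\ \varphi(y)=i}w(\varphi^{y\to j}).
$$
These are the usual operators of the general linear Lie algebra on a tensor power. Expanding both products shows that
\begin{equation}\label{eq:comm}
E_{ij}E_{jl}-E_{jl}E_{ij}=E_{il}\qquad(i<j<l).
\end{equation}

We call $(X,\Omega,I,w)$ a \emph{balanced system} if the following conditions hold.
\begin{enumerate}
\setlength{\itemsep}{-1pt}
\item[(B1)] The function $w$ is $\Gamma$-invariant and not identically zero. Each of the sets $P=\{w>0\}$ and $Q=\{w<0\}$ contains at most one orbit of $\Gamma$.
\item[(B2)] All members of $P\cup Q$ have the same multiset of labels, and it contains the largest label of $I$.
\item[(B3)] $E_{ij}w=0$ for all $i<j$.
\end{enumerate}
Let $\varphi\in P$, $\varphi(x)=j$ and $i<j$. The sum $(E_{ij}w)(\varphi^{x\to i})$ has the positive term $w(\varphi)$, so it also has a negative term. Thus \emph{there is a point $y$ with $\varphi(y)=i$ such that exchanging the labels of $x$ and $y$ turns $\varphi$ into a member of $Q$}. We call this the \emph{exchange property}. It also holds with $P$ and $Q$ interchanged. In particular, $P$ and $Q$ are both non-empty, and every label occurs in each of their members.

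Our aim is to bound the number of labels. The \emph{content} of a set of points under a labelling is the multiset of their labels. We write $c-j+i$ for the content obtained from $c$ by replacing one $j$ with $i$.

\begin{lemma}\label{le:content}
Consider a balanced system with $|I|\ge3$ and a $\Gamma$-invariant partition of $\Omega$ into blocks.
\begin{enumerate}
\setlength{\itemsep}{-1pt}
\item[(a)] For each orbit of $\Gamma$ on the blocks, the multiset of contents of the blocks in that orbit is the same for all members of $P\cup Q$.
\item[(b)] If the points $x$ and $y$ in the exchange property lie in different blocks, and the block of $x$ has content $c$ under $\varphi$, then the block of $y$ has content $c-j+i$ under $\varphi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Associate with each block a formal symbol recording its orbit and its content, and add these symbols over all blocks. The sum has one value $\Phi_P$ on $P$ and one value $\Phi_Q$ on $Q$. An exchange inside a block does not alter it. An exchange between blocks with symbols $u,v$, whose new symbols are $u',v'$, gives
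\begin{equation}\label{eq:profile}
\Phi_Q-\Phi_P=u'+v'-u-v.
\end{equation}
Here $u'\ne u$ and $v'\ne v$, and $u'=v$ holds if and only if $v'=u$. So either the right-hand side vanishes or there is no cancellation in it.

Suppose that $\Phi_P\ne\Phi_Q$, and fix a symbol with negative coefficient in $\Phi_Q-\Phi_P$. For every pair $i<j$, the exchange property gives an identity \eqref{eq:profile} without cancellation. Hence some symbol with positive coefficient arises from the fixed one by replacing one of $i,j$ with the other. There are at most two symbols with positive coefficient, and each accounts for at most one pair. But there are at least three pairs. This proves (a). The right-hand side of \eqref{eq:profile} therefore vanishes, so $v=u'$, which gives (b).
\end{proof}

There are two simple ways to pass to a smaller system.

\begin{lemma}\label{le:restrict}
Let $(X,\Omega,I,w)$ be a balanced system and let $f\in P$. Suppose that either
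\begin{enumerate}
\setlength{\itemsep}{-1pt}
\item[(a)] $J\subseteq I$, $|J|\ge2$ and $Y=f^{-1}(J)$; or
\item[(b)] $J=I$, $|I|\ge 3$, and $Y$ is the orbit of a point that has the largest label under $f$.
\end{enumerate}
Then there is a balanced system $(X',Y,J,w')$ with $w'(f|_Y)>0$, where $X'$ is obtained by refining the colouring of $X$.
\end{lemma}

\begin{proof}
Refine the colouring by marking the points of $Y$ and recording $f(x)$ at each $x\in\Omega\setminus Y$. For $\psi\in J^Y$, let $\hat\psi$ be its extension to $\Omega$ by $f$, and put $w'(\psi)=w(\hat\psi)$. An automorphism of $X$ that takes $\hat\psi_1$ to $\hat\psi_2$ preserves $Y$ in both cases. Hence it preserves $f$ outside $Y$ and belongs to $\Aut X'$. This gives (B1), and (B2) is clear.

Let $i<j$ be in $J$. In case (a), no point outside $Y$ has label $i$, so $(E_{ij}w')(\psi)=(E_{ij}w)(\hat\psi)=0$. In case (b), Lemma \ref{le:content}(a), applied to the partition into orbits, shows that the content of $Y$ is constant on $P\cup Q$. So the sum $(E_{ij}w)(\hat\psi)$ cannot have both a non-zero term with $y\in Y$ and one with $y\notin Y$. The terms with $y\in Y$ therefore add up to zero, which is (B3).
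\end{proof}

Next we show that high labels force a large group. The \emph{rank} of a label is the number of labels below it.

\begin{lemma}\label{le:count}
In a balanced system, every $f\in P\cup Q$ satisfies
$$
2|\Gamma|\ge|P\cup Q|\ge\prod_{x\in\Omega}\bigl(1+\operatorname{rank}f(x)\bigr).
$$
\end{lemma}

\begin{proof}
The first inequality follows from (B1). For the second, identify labels with their ranks, and extend $w$ by zero to all non-negative integer vectors indexed by $\Omega$. Write $|\chi|$ for the sum of the entries of such a vector. By (B2), we may assume that $f$ is the lexicographically largest member of $P\cup Q$, and all members have the same sum $t$.

For a real polynomial $p$ in variables $z=(z_x)_{x\in\Omega}$, put $\Lambda(p)=\sum_\varphi w(\varphi)p(\varphi)$. Let $p_\chi=\prod_x\binom{z_x}{\chi(x)}$, and let $e_y$ be the unit vector at $y$. If $|\chi|=t$, then $\Lambda(p_\chi)=w(\chi)$. The identity $(a-m)\binom am=(m+1)\binom a{m+1}$ gives
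$$
(t-|\chi|)\,\Lambda(p_\chi)=\sum_{y\in\Omega}(\chi(y)+1)\,\Lambda(p_{\chi+e_y}).
$$
For $|\chi|=t-1$, the right-hand side equals $\sum_{j\ge1}j\,(E_{j-1,j}w)(\chi)=0$ if $\chi\in I^\Omega$, and all its terms vanish otherwise. By downward induction, $\Lambda(p_\chi)=0$ whenever $|\chi|<t$. Hence $\Lambda$ vanishes on all polynomials of degree less than $t$, and $\Lambda(z^\chi)=w(\chi)\prod_x\chi(x)!$ for $|\chi|=t$.

It suffices to show that the monomials $z^\psi$ with $\psi\le f$ coordinatewise are linearly independent as functions on $P\cup Q$. Suppose that a non-trivial combination $p$ of them vanishes there. Among its monomials of highest degree, let $z^\psi$ have the lexicographically smallest exponent. The monomials of degree $t$ in $z^{f-\psi}p$ are $z^f$ and possibly some with lexicographically larger exponents, at which $w$ is zero. So $\Lambda(z^{f-\psi}p)$ is a non-zero multiple of $w(f)$. But $z^{f-\psi}p$ vanishes on $P\cup Q$, a contradiction.
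\end{proof}

We come to the main result of this section.

\begin{lemma}\label{le:bound}
If $(X,\Omega,I,w)$ is a balanced system and $|V(X)|+|\Omega|\le M$, then $|I|\le\kappa(M)\log|\Omega|$.
\end{lemma}

\begin{proof}
Fix $M$, and write $k=k(M)$ and $\kappa=\kappa(M)$. Since $x/\log x$ increases for $x\ge3$, we have
\begin{equation}\label{eq:b}
b\le\kappa\log b\qquad\text{for all integers $b$ with }2\le b\le k.
\end{equation}
Take a counterexample with $N=|\Omega|$ as small as possible. Then $N\ge|I|>\kappa\log N\ge80$, and $N>k$ by \eqref{eq:b}. Also $k\ge\log N$. Fix $f\in P$, and let $s$ be the largest label. By Lemma \ref{le:restrict}(b) and minimality, $\Gamma$ is transitive.

\medskip
\emph{Step 1: $|\Gamma|>8^N$.}
Let $J$ consist of the labels of rank at least $80$, so that $|J|>\kappa\log(N/2)$. By Lemma \ref{le:restrict}(a) and minimality, $|f^{-1}(J)|>N/2$. Lemma \ref{le:count} gives $2|\Gamma|\ge81^{N/2}>2\cdot8^N$.

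\medskip
\emph{Step 2: there is no invariant partition into blocks of size $b$ with $2\le b\le k$.}
Suppose there is one. Among the blocks in which $s$ occurs under $f$, choose a block $B$ in which it occurs least often, and let $c$ be its content. By \eqref{eq:b} we have $|I|>b$, so some label $i$ is missing from $c$. By the exchange property and Lemma \ref{le:content}(b), another block has content $c-s+i$. By the choice of $B$, it follows that exactly one point $x\in B$ has label $s$.

Let $J=I\setminus f(B\setminus\{x\})$. Then $s\in J$, and $|J|>\kappa\log N-b\ge\kappa\log(N/b)\ge80$. Apply Lemma~\ref{le:restrict}(a) to $J$, and then apply Lemma \ref{le:restrict}(b) to the orbit of $x$ in the new system. The point $x$ is the only point of $f^{-1}(J)$ in its block, so the same is true of every point of that orbit. We obtain a system with label set $J$ and at most $N/b$ points, contradicting minimality.

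\medskip
Now take an invariant partition whose block size $b\ge2$ is least possible, allowing $b=N$. By Step~2, $b>k$. The stabilizer of each block induces a primitive group on it.

\medskip
\emph{Step 3: $\Gamma$ contains $\Sym(B)$ for every block $B$.}
Let $K$ be the normal subgroup of $\Gamma$ that preserves every block. Its index is at most $(N/b)!\le N^{N/b}\le2^N$, so $|K|>4^N$. The groups $K^B$ that it induces on the blocks all have the same order, which must exceed $4^b$. Each $K^B$ is normal in the primitive group induced on $B$. By Lemma \ref{le:groups}(c) that group contains $\Alt(B)$, and hence so does $K^B$.

Let $L=K\cap\prod_B\Alt(B)$. This is a normal subgroup of $\Gamma$, of order at least $|K|/2^{N/b}>2^N$. It contains the derived subgroup of $K$, so it projects onto each $\Alt(B)$. Apply Lemma \ref{le:groups}(d). Two blocks are in the same class exactly when the corresponding projections of $L$ have the same kernel. So $\Gamma$ permutes the classes, and they all have the same size $d$.

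Since $b>6$, every isomorphism $\Alt(B)\to\Alt(B')$ is induced by a bijection $B\to B'$. Hence, for $x\in B$, each block in the class of $B$ contains exactly one point $y$ with $L_y=L_x$. The other blocks contain none, since $L_x$ is transitive on each of them. So equality of stabilizers in $L$ defines an invariant partition of $\Omega$ into sets of size $d$. By Step 2, either $d=1$ or $d>k$. In the second case,
$$
|L|\le(b!)^{N/(bd)}\le N^{N/d}\le2^N,
$$
which is false. Therefore $d=1$, and $\Gamma$ contains every $\Alt(B)$. Give each point of $\Omega\setminus B$ a new colour of its own and apply Lemma \ref{le:alt}. It follows that $\Gamma$ contains $\Sym(B)$.

\medskip
\emph{Step 4: passing to the blocks.}
By Step 3, the value of $w$ depends only on the content of each block. Let $c$ be the content under $f$ of a block in which $s$ occurs, and put $c_i=c-s+i$ for $i\in I$. These contents are distinct. Let $Y$ be the set of blocks whose content under $f$ is one of them. For $\psi\in I^Y$, let $\hat\psi$ be any labelling that gives each $B\in Y$ the content $c_{\psi(B)}$ and agrees with $f$ on the other blocks. Put $w'(\psi)=w(\hat\psi)$.

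Form $X'$ from $X$ by recording $f(x)$ in the colour of each point $x$ outside the blocks of $Y$, and adding one vertex for each $B\in Y$, adjacent to the points of $B$. Give the added vertices a common new colour, and identify them with $Y$. The automorphisms of $X'$ correspond to those automorphisms of $X$ that preserve $Y$ and preserve $f$ on the other blocks. Any automorphism of $X$ taking $\hat\psi_1$ to $\hat\psi_2$ is of this kind, since membership in $Y$ can be read from the contents. So $(X',Y,I,w')$ satisfies (B1). It satisfies (B2) by Lemma \ref{le:content}(a).

For (B3), suppose that the sum $(E_{ij}w')(\psi)$ has a non-zero term. Then the multiset of block contents of $\hat\psi$ is that of $f$ with one $c_j$ replaced by $c_i$. By Lemma \ref{le:content}(a), a term $w(\hat\psi^{y\to j})$ of $(E_{ij}w)(\hat\psi)$ can be non-zero only if the block $B$ of $y$ has content $c_i$. In that case $B\in Y$, and the term equals $w'(\psi^{B\to j})$. If $m\ge1$ is the multiplicity of $i$ in $c_i$, we get
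$$
m\,(E_{ij}w')(\psi)=(E_{ij}w)(\hat\psi)=0.
$$
Thus $(X',Y,I,w')$ is balanced. It has $|Y|\le N/2$ points, and $|V(X')|+|Y|\le|V(X)|+N\le M$. This contradicts minimality.
\end{proof}

\section{Reconstruction of sparse graphs and generalizations}\label{sec:main}

In Lemmas \ref{le:multiset} to \ref{le:thread}, $G$ and $H$ are non-isomorphic graphs with $n\ge3$ vertices and the same deck, and $h=h(n)$. By Lemma \ref{le:classical}, both are connected and have the same excess $r\ge1$. Their cores are isomorphic when they have leaves, since they then share a leaf-deleted card. Otherwise both equal their cores. In either case, the cores have the same number of vertices.

We partition the vertices of the core $C$ of $G$ into ordered tuples, called \emph{cells}. Each kernel vertex forms a cell. A thread with internal vertices $v_1,\dots,v_\ell$ contributes the cells
$$
(v_1,v_2,\dots,v_{\lfloor \ell/2\rfloor})\qquad\text{and}\qquad(v_\ell,v_{\ell-1},\dots,v_{\ell+1-\lfloor \ell/2\rfloor})
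$$
if $\ell\ge2$, and its middle vertex forms a cell if $\ell$ is odd. Every automorphism of $C$ maps cells to cells and preserves their order.

A \emph{pattern} is a tuple of rooted trees, each taken up to isomorphism. A \emph{decoration} $\varphi$ assigns to each cell a pattern of the same length. The \emph{size} of a tree, pattern or decoration is its total number of edges, and objects of size zero are \emph{trivial}. Attaching the trees of $\varphi$ to $C$ produces a graph $G(\varphi)$. Two such graphs are isomorphic exactly when the decorations lie in the same orbit of $\Aut C$. If $G$ has leaves, we can write $G=G(f)$ and $H\cong G(g)$, where $f$ and $g$ lie in different orbits and have the same size $t$.

A \emph{pruning} of a rooted tree is a subtree containing the root. Patterns and decorations are pruned tree by tree. We write $\pr(A,A')$ for the number of prunings of $A'$ that have isomorphism type $A$. The subgraphs of $G$ isomorphic to $G(\chi)$ all contain $C$, and they correspond to the prunings of $f$ whose type lies in the orbit of $\chi$. By Lemma \ref{le:classical}(a),
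\begin{equation}\label{eq:kelly}
\sum_{\chi\in\mathcal S}\pr(\chi,f)=\sum_{\chi\in\mathcal S}\pr(\chi,g)
\end{equation}
for every $\Aut C$-invariant set $\mathcal S$ of decorations of size less than $t$.

The next lemma is a variant of the classical reconstruction of limbs \cite{bondy,GH}. We include a proof, since we need it for patterns.

\begin{lemma}\label{le:multiset}
If $t\ge3$, then $f$ and $g$ have the same multiset of patterns.
\end{lemma}

\begin{proof}
A multiset of patterns, or of rooted trees, with sizes between $1$ and $m-1$ is determined by the sums of $\pr(A,\cdot)$ over its members, for $A$ of size between $1$ and $m-1$. To see this, consider a largest $A$ whose multiplicities in two such multisets differ.

It follows by induction on $m$ that a rooted tree of size $m$ is determined by its numbers of prunings of each type of size less than $m$. This is clear for $m\le1$. For $m\ge2$, the prunings of size one give the degree of the root. If it is one, delete the root and use induction. Otherwise split the tree at the root into branches, one for each edge at the root. The prunings with root degree one determine the multiset of branches, by the first paragraph.

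Apply \eqref{eq:kelly} to the decorations in which one cell has pattern $A$ and all others are trivial. With $x$ running over the cells, we obtain
\begin{equation}\label{eq:single}
\sum_x\pr(A,f(x))=\sum_x\pr(A,g(x))
\end{equation}
for every pattern $A$ of size between $1$ and $t-1$. If neither $f$ nor $g$ has a pattern of size $t$, they therefore have the same non-trivial patterns. Counting cells of each length shows that the trivial ones agree too.

Otherwise one of $f,g$ has a single non-trivial pattern. So has the other, by \eqref{eq:kelly} applied to the decorations of size two with two non-trivial patterns. By \eqref{eq:single}, these two patterns have the same length, and their $i$th trees $R_i$ and $R_i'$ have the same number of prunings of each type of size less than $t$. In particular, $R_i$ and $R_i'$ are trivial for the same indices $i$. So for each $i$, either both have size $t$ or both have smaller size. In the first case they are isomorphic by the second paragraph. In the second, each is a pruning of the other, so again they are isomorphic.
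\end{proof}

\begin{lemma}\label{le:limb}
The limbs of $G$ at the vertices of any one cell have at most $h-1$ edges altogether. The same holds for $H$.
\end{lemma}

\begin{proof}
By symmetry it is enough to treat $G$. Suppose that a cell carries a pattern $A_s$ of size $s$. We may assume that $s\ge3$, so that $f$ and $g$ are defined and have the same multiset $\mu$ of patterns. Define a function on decorations by
$$
W(\varphi)=|\{\gamma\in\Aut C:\gamma f=\varphi\}|-|\{\gamma\in\Aut C:\gamma g=\varphi\}|.
$$
It is invariant under $\Aut C$, positive on the orbit of $f$, negative on the orbit of $g$, and zero elsewhere. Since $\pr(\chi,\gamma f)=\pr(\gamma^{-1}\chi,f)$, equation \eqref{eq:kelly} gives
\begin{equation}\label{eq:W}
\sum_\varphi W(\varphi)\pr(\chi,\varphi)=0\qquad\text{for every decoration $\chi$ of size $t-1$.}
\end{equation}

Delete non-root leaves from $A_s$ one at a time to get patterns $A_{s-1},\dots,A_0$, where $A_i$ has size $i$. Let $I=\{0,\dots,s\}$, and let $\Omega$ be the set of cells whose pattern in $f$ is one of the $A_i$. For $\psi\in I^\Omega$, let $\hat\psi$ be the decoration that assigns $A_{\psi(x)}$ to each $x\in\Omega$ and agrees with $f$ elsewhere. Put $w(\psi)=W(\hat\psi)$.

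Identify each cell in $\Omega$ with its first vertex. Let $X$ be the graph $C$, coloured as follows. The first vertices of the cells in $\Omega$ receive one colour and their remaining vertices a second colour. Every other vertex is coloured by the isomorphism type of its limb in $G$. An automorphism of $C$ taking $\hat\psi_1$ to $\hat\psi_2$ preserves $\Omega$ and hence all these colours. So $(X,\Omega,I,w)$ satisfies (B1), and it satisfies (B2) by Lemma \ref{le:multiset}.

Suppose that the sum $(E_{j-1,j}w)(\psi)$ has a non-zero term. Then $\hat\psi$ has size $t-1$, and its multiset of patterns is $\mu$ with one $A_j$ replaced by $A_{j-1}$. Put $\chi=\hat\psi$ in \eqref{eq:W}. A decoration $\varphi$ that contributes differs from $\hat\psi$ in one cell and has multiset $\mu$. So it is obtained by changing one $A_{j-1}$ to $A_j$, and \eqref{eq:W} becomes
$$
\pr(A_{j-1},A_j)\,(E_{j-1,j}w)(\psi)=0.
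$$
Thus $E_{j-1,j}w=0$ for all $j\ge1$, and (B3) follows from \eqref{eq:comm}. Lemma \ref{le:bound}, with $M=2n$, gives $s+1\le h$.
\end{proof}

Once the limbs are known to be small, a single card deals with a long thread.

\begin{lemma}\label{le:thread}
Every thread of $G$ has fewer than $17h$ internal vertices.
\end{lemma}

\begin{proof}
Suppose that a thread has internal vertices $v_1,\dots,v_\ell$ with $\ell\ge17h$. Let $d_i$ be the height of the limb at $v_i$. By Lemma \ref{le:limb}, $\sum_i d_i\le3(h-1)$. Call an index $j$ \emph{blocked} if $|i-j|\le d_i+1$ for some $i$ with $d_i\ge1$. The number of blocked indices is at most
$$
\sum_{i:\ d_i\ge1}(2d_i+3)\le5\sum_i d_i\le15h-15.
$$
At least $15h-2$ indices $j$ satisfy $j-1\ge h$ and $\ell-j\ge h$. Choose one that is not blocked. Then $v_j$ has degree two in $G$. By Lemma \ref{le:classical}(a), we may assume that $H$ is obtained from $G-v_j$ by adding a vertex $v'$ of degree two.

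Let $F_1$ be the tree formed by the path $v_1\dots v_{j-1}$ and the limbs at its vertices. Define $F_2$ in the same way from $v_{j+1}\dots v_\ell$. Each has at least $h$ vertices and is joined to the rest of $G-v_j$ by a single edge. If $v'$ had no neighbour in one of them, that tree would lie outside the core of $H$, in a limb of size at least $h$. This contradicts Lemma \ref{le:limb}. So $v'$ has one neighbour in $F_1$ and one in $F_2$.

The core of $H$ is therefore obtained from $C$ by replacing $v_1\dots v_\ell$ with the path from $v_1$ to $v_\ell$ that runs through $F_1$, $v'$ and $F_2$. As the cores have the same order, this path has $\ell$ vertices. Since $j$ is not blocked, $v_{j-1}$ is the unique vertex of $F_1$ farthest from $v_1$, and $v_{j+1}$ is the unique vertex of $F_2$ farthest from $v_\ell$. So these are the neighbours of $v'$, and $H\cong G$, a contradiction.
\end{proof}

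\begin{theorem}\label{th:main}
Every graph with $n\ge3$ vertices and at most
$$
n+\frac{n}{62\,h(n)}
$$
edges is reconstructible.
\end{theorem}

\begin{proof}
Suppose that $G$ is not reconstructible. Then it is connected and has excess $r\ge1$. There are at most $2r$ kernel vertices, and by Lemma \ref{le:limb} each of their limbs has at most $h$ vertices. There are at most $3r$ threads. By Lemmas \ref{le:limb} and \ref{le:thread}, the limbs at the internal vertices of a thread have fewer than $17h+3h=20h$ vertices altogether, roots included. Hence $n<2rh+60rh=62rh$, and $G$ has more than $n+n/(62h)$ edges.
\end{proof}

Since $h(n)\sim3(\log n)^2/\log\log n$, this is the result announced in the abstract. It shows that a counterexample to the conjecture with excess $r$ has order bounded in terms of $r$, the bound being $O(r(\log r)^2/\log\log r)$ as $r\to\infty$. We have not optimized the constants, and for $n\le80000$ the theorem adds nothing to Lemma \ref{le:classical}.

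Lemmas \ref{le:limb} and \ref{le:thread} make no assumption on the number of edges. So it is enough that a small part of the graph be sparse. For a set $U$ of vertices, let $e(U)$ be the number of edges with at least one end in $U$.

\begin{theorem}\label{th:local}
Let $G$ be a graph with $n\ge3$ vertices. Suppose that some set $U$ of at least $20\,h(n)$ vertices induces a connected subgraph and satisfies
$$
e(U)\le|U|+\frac{|U|}{122\,h(n)}.
$$
Then $G$ is reconstructible.
\end{theorem}

\begin{proof}
Suppose not, and let $C$ be the core of $G$. If $U$ contains no kernel vertex, then it lies in one limb, or in the limbs at the internal vertices of one thread. Then $|U|<20h$, which is excluded. So $U$ contains a kernel vertex.

Put $u=e(U)-|U|$. Assign to each vertex of $U$ outside $C$ the edge leading from it towards the root of its limb. These edges are distinct and do not belong to $C$. So at most $|U\cap V(C)|+u$ edges of $C$ meet $U$, and
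$$
\sum_{v\in U\cap V(C)}(\deg_C v-2)\le2u.
$$
Hence $U$ contains at most $2u$ kernel vertices, and they are incident with at most $6u$ threads. Being connected, $U$ is covered by the limbs at these kernel vertices and at the internal vertices of these threads. Therefore $|U|<2uh+6u\cdot20h=122uh$, contrary to the hypothesis.
\end{proof}

For instance, a tree joined to the rest of the graph by a single edge has $e(U)=|U|$. So every graph with a pendant tree of order at least $20h(n)$ is reconstructible, whatever the rest of it may be. An induced tree joined to the rest by two edges has $e(U)=|U|+1$, and then order $122h(n)$ suffices. This includes a path of vertices of degree two.

The deck of a graph determines the deck of its complement, so both theorems also hold for the complements of the graphs considered. Greenwell \cite{greenwell} proved that a reconstructible graph with at least four edges and no isolated vertices is also determined by its edge-deleted subgraphs. Hence the edge-reconstruction conjecture holds for all such graphs covered by either theorem.

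We do not know whether the logarithmic factors in Theorem \ref{th:main} can be removed, that is, whether all graphs with at most $(1+\varepsilon)n$ edges can be shown to be reconstructible for some fixed $\varepsilon>0$. Our proof bounds each limb and each thread separately. A linear range would require a constant bound on their average contribution over the kernel.

\end{document}
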